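\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{Surface subgroups of random triangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the random group with $n$ generators and about $n^{3d}$ relators of length three. It is known that $G$ is free for $d<1/3$, trivial for $d>1/2$, and an infinite hyperbolic group with property (T) in between. We answer Gromov's surface subgroup question for these groups: for every $1/3<d<1/2$, the group $G$ contains a quasiconvex subgroup isomorphic to the fundamental group of a closed hyperbolic surface, a.a.s.\footnote{A statement holds a.a.s.\ (asymptotically almost surely) if its probability tends to $1$ as $n\to\infty$.} We also determine the growth exponent of the least genus $g(G)$ of a surface subgroup. For relators of any fixed length $k\ge3$ we show that, a.a.s.,
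\[
g(G)=n^{\frac{k(1-2d)}{k-2}+o(1)}\qquad\mbox{if}\qquad 1/k<d<1/2 .
\]
\end{abstract}

\section{Introduction}

Fix an integer $k\ge 3$, and let $\Omega$ be the set of cyclically reduced words of length $k$ in the letters $a_1^{\pm1},\dots,a_n^{\pm1}$. Form a subset $R\subset\Omega$ by keeping each word independently with probability $p$, and put
\[
G=\langle a_1,\dots,a_n\mid R\rangle .
\]
We say that $G$ has {\it density} $d$ if $p=n^{k(d-1)+o(1)}$, so that there are about $n^{kd}$ relators. The case $k=3$ is the {\it triangular model} of \.Zuk \cite{Zuk}, and $k=4$ is the {\it square model} \cite{Odr}.

As $n\to\infty$, the group $G$ is a.a.s.\ free for $d<1/k$, infinite and hyperbolic for $d<1/2$, and of order at most two for $d>1/2$; see \cite{Zuk,Oll,ALS,Odr,AR}. In the triangular model $G$ has property (T) for $d>1/3$, see \cite{Zuk,KK}. This makes the model a standard source of hyperbolic Kazhdan groups.

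Gromov asked whether every one-ended hyperbolic group contains a {\it surface subgroup}, that is, a copy of the fundamental group of a closed orientable surface of genus at least two. Kahn and Markovic \cite{KM} proved this for closed hyperbolic 3-manifold groups, and Wilton \cite{Wil} for graphs of free groups with cyclic edge groups. For random groups the main earlier result concerns the opposite limit to ours.

\medskip\noindent
{\bf Theorem:} [See D. Calegari and A. Walker \cite{CW}] {\it Fix $m\ge2$ and $0<d<1/2$. The group with $m$ generators and $(2m-1)^{d\ell}$ random relators of length $\ell$ contains a quasiconvex surface subgroup with probability tending to $1$ as $\ell\to\infty$.}
\medskip

Their surface is assembled from copies of a single long relator, using the equidistribution of its subwords. Relators of bounded length offer nothing of this kind. As far as we know, no surface subgroup has been found in the triangular model at any density.

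Throughout the paper we write
\[
\beta_*=\frac{k(1-2d)}{k-2}.
\]
The range $1/k<d<1/2$ corresponds to $0<\beta_*<1$. Our results are the following.

\medskip\noindent
{\bf Theorem A:} [See Theorem \ref{exists}] {\it Let $1/k<d<1/2$ and $\epsilon>0$. Then a.a.s.\ $G$ contains a quasiconvex surface subgroup of genus at most $n^{\beta_*+\epsilon}$.}
\medskip

Thus surface subgroups exist at every density strictly between the free and the finite regimes. The bound on the genus has the best possible exponent:

\medskip\noindent
{\bf Theorem B:} [See Theorem \ref{absent}] {\it Let $1/k<d<1/2$ and $\epsilon>0$. Then a.a.s.\ every homomorphism to $G$ from the fundamental group of a closed orientable surface of genus at most $n^{\beta_*-\epsilon}$ lifts to the free group on $a_1,\dots,a_n$.}

\medskip\noindent
{\bf Theorem C:} [See Corollary \ref{genus}] {\it For $1/k<d<1/2$ the least genus of a surface subgroup of $G$ is $n^{\beta_*+o(1)}$, a.a.s. In the triangular model it is $n^{3-6d+o(1)}$.}
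\medskip

The same statements hold when the number of relators is prescribed, see Remark \ref{uniform}. The exponent $\beta_*$ also governs the smallest even cover of a $k$-uniform hypergraph with $n^{kd}$ edges, in Feige's conjecture proved in \cite{GKM}. An even cover can be glued into a closed surface, but that surface need not be $\pi_1$-injective.

Our plan comes from Costa, Farber and Horak \cite[\S7]{CFH}, who found an essential projective plane in a random clique complex in two steps. First, sparsity of small subcomplexes and a local-to-global principle give a uniform isoperimetric constant. Consequently an inessential copy of the surface extends to one of finitely many larger complexes. Second, a comparison of the numbers of embeddings shows that some copy has no such extension.

Their second step uses Chebyshev's inequality for one fixed surface. By Theorem B, no fixed surface can serve here. We use instead a random surface of polynomial size with bounded vertex degrees (\S\ref{surfaces}). We then couple it with $R$ so that its faces are relators, while the other relators are essentially no more likely to be present than if they were independent of it (\S\ref{containment}).

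Our methods say nothing at the endpoints $d=1/k$ and $d=1/2$. We also leave open the corresponding problem for Linial--Meshulam complexes and clique complexes, where labels sit on vertices and the estimates of \S\ref{surfaces} do not apply.

We close with some conventions. The numbers $k$ and $d\in(1/k,1/2)$ are fixed, and $n$ is large. The presentation complex of $G$ is denoted by $X$, and the 1-skeleton of its universal cover $\tilde X$ is the Cayley graph. A generator {\it occurs} in a set of words if it or its inverse appears in one of them. We will often use the identity
\begin{equation}\label{exponent}
k(d-1)=-\frac k2-\Big(\frac k2-1\Big)\beta_* .
\end{equation}

\section{The containment problem}\label{containment}

A {\it $p$-random} subset of a finite set contains each element independently with probability $p$. A random subset $A$ is {\it $q$-spread} if $\PP(S\subset A)\le q^{|S|}$ for every set $S$.

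Part (a) of the next theorem is a form of the spread lemma \cite{ALWZ,FKNP}, and we prove it by the resampling argument of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}. Our addition is the observation that their construction also gives part (b).

\begin{theorem}\label{coupling}
Fix $\theta>0$. For each $n$ let $Z$ be a random variable with finitely many values, and let $A=A(Z)$ be a subset of a finite set $\Omega$ with $|A|\le n$. Suppose that $A$ is $pn^{-\theta}$-spread, where $0<p\le1/2$. Then $Z$ and a $p$-random set $V\subset\Omega$ can be defined on one probability space so that:
\begin{enumerate}
\item[{\rm(a)}] $A\subset V$, a.a.s.;
\item[{\rm(b)}] $\PP(U\subset V\mid Z=z)\le(2p)^{|U|}$ for every value $z$ and every $U\subset\Omega\setminus A(z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $m=\lceil3/\theta\rceil$, $q=pn^{-\theta}$ and $\lambda=(mn^{-\theta})^{1/2}$. Define $\rho$ by $(1-\rho)^m=1-p$. Then $p\le m\rho\le2p$ and $q/\rho\le\lambda^2$. Take independent $\rho$-random sets $V_1,\dots,V_m$ and an independent copy $Z_0$ of $Z$. The set $V=V_1\cup\dots\cup V_m$ is $p$-random.

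We construct $Z_1,\dots,Z_m$ in turn. Write
\[
\mathcal V_j=(V_1,\dots,V_j),\qquad B_j=A(Z_j)\setminus(V_1\cup\dots\cup V_j),\qquad Y_j=B_{j-1}\cup V_j .
\]
Using fresh randomness, draw $Z_j$ from the conditional law of $Z_{j-1}$ given $\mathcal V_{j-1}$ and $Y_j$. Then
\begin{equation}\label{samelaw}
(Z_j,\mathcal V_{j-1},Y_j)\quad\mbox{and}\quad(Z_{j-1},\mathcal V_{j-1},Y_j)\quad\mbox{have the same law.}
\end{equation}
In particular $Z_m$ has the law of $Z$. We show that it satisfies (a) and (b).

Let $U_1,\dots,U_m$ be disjoint from $A(z)$. Since $V_j\subset Y_j$, statement (\ref{samelaw}) gives
\begin{align*}
\PP(Z_j=z,\ U_i\subset V_i\mbox{ for }i\le j)
&\le\PP(Z_{j-1}=z,\ U_i\subset V_i\mbox{ for }i<j,\ U_j\subset Y_j)\\
&=\rho^{|U_j|}\,\PP(Z_{j-1}=z,\ U_i\subset V_i\mbox{ for }i<j).
\end{align*}
The equality holds because $U_j$ misses $B_{j-1}$ when $Z_{j-1}=z$, and $V_j$ is independent of $(Z_{j-1},\mathcal V_{j-1})$. Iterating, and summing over the $m^{|U|}$ ways to split $U$ into sets $U_1,\dots,U_m$, we obtain (b).

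To prove (a), let $B'=A(Z_j)\setminus(V_1\cup\dots\cup V_{j-1})$. By (\ref{samelaw}) we have $B'\subset Y_j$, so
\[
B_j=B'\setminus V_j\subset B'\cap B_{j-1}.
\]
Hence all the sets $B_j$ lie in $B_0=A(Z_0)$. Condition on $\mathcal V_{j-1}$, and write $B=B_{j-1}$ and $Y=Y_j$. The law $\mu$ of $B$ is $q$-spread, because $B\subset B_0$ and $B_0$ is independent of $\mathcal V_{j-1}$. For $b\subset y$ we have
\[
\PP(B=b,\,Y=y)=\mu(b)\rho^{-|b|}\,\PP(V_j=y).
\]
Set $L(y)=\sum_{b\subset y}\mu(b)\rho^{-|b|}$. Then $\PP(Y=y)=L(y)\PP(V_j=y)$, and so $\PP(L(Y)\le\sqrt\lambda)\le\sqrt\lambda$.

Given $B$ and $V_j$, the set $B'$ equals $b\subset Y$ with probability $\mu(b)\rho^{-|b|}/L(Y)$. Given $B$ alone, the event $b\subset Y$ has probability $\rho^{|b\setminus B|}$. Therefore
\begin{align*}
\PP\big(|B'\cap B|>\lambda|B|,\ L(Y)>\sqrt\lambda\big)
&\le\lambda^{-1/2}\,\E\sum_{b:\ |b\cap B|>\lambda|B|}\mu(b)\rho^{-|b\cap B|}\\
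&\le\lambda^{-1/2}\,\E\sum_{s>\lambda|B|}\binom{|B|}{s}\Big(\frac q\rho\Big)^s\\
&\le\lambda^{-1/2}\sum_{s\ge1}(3\lambda)^s=O(\sqrt\lambda).
\end{align*}
It follows that a.a.s.\ $|B_j|\le\lambda|B_{j-1}|$ for all $j\le m$. Since $\lambda^mn\to0$, the set $B_m$ is a.a.s.\ empty.
\end{proof}

\section{Uniform hyperbolicity}

We describe maps from surfaces to $X$ by pictures, see \cite{BP}. A {\it picture} on a compact surface $\Theta$ consists of finitely many disjoint discs in the interior of $\Theta$, called {\it nodes}, and a compact 1-manifold properly embedded in the complement of their interiors. Each component of the 1-manifold has a transverse orientation and is labelled by a generator. The components which are intervals are called {\it arcs}. Each node carries a relator, which is spelled by the labels around it from a chosen point in a chosen direction.

An end of an arc on a node has a {\it type}, consisting of the relator of the node and a position in that relator. A picture is {\it reduced} if no arc has two ends of the same type.

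A picture defines a map $\Theta\to X$, and every map which is an edge path on $\partial\Theta$ is homotopic, relative to $\partial\Theta$, to such a map. If an arc has two ends of the same type, they lie on distinct nodes which are mirror images across the arc. A homotopy supported near the arc and these nodes removes both nodes. Hence every homotopy class contains a reduced picture. A picture with $F$ nodes on a disc expresses its boundary word as a product of $F$ conjugates of relators and their inverses.

\begin{theorem}\label{iso}
For every $0\le\beta'<\beta_*$ there is $c>0$, depending only on $k$, $d$ and $\beta'$, such that a.a.s.\ the following holds. Every reduced picture with $F$ nodes on a compact connected orientable surface $\Theta$ of genus at most $n^{\beta'}$ has at least $cF$ ends of arcs on $\partial\Theta$.
\end{theorem}

The proof is deferred to the Appendix. When $\Theta$ is a disc this is the familiar linear isoperimetric inequality. Such an inequality makes the Cayley graph hyperbolic, with a constant depending only on the isoperimetric constant and the length of the relators; see \cite{Gro} and \cite[III.H.2.9]{BH}. We thus recover the following known fact.

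\begin{corollary}\label{hyp}
There are $c,\delta>0$, depending only on $k$ and $d$, such that a.a.s.\ the Cayley graph of $G$ is $\delta$-hyperbolic, and every word of length $L$ which is trivial in $G$ bounds a reduced picture on a disc with at most $L/c$ nodes.
\end{corollary}

A relator may appear many times in a picture. We deal with this by sorting relators according to multiplicity, as in \cite{Oll,BHK} and the appendix of \cite{CFH}.

\begin{lemma}\label{levels}
Let $\mathcal W$ be a set of nodes in a reduced picture, and let $E$ be a set of generators. Let $U_j$ be the set of relators carried by at least $j$ nodes of $\mathcal W$, and let $e_E(U_j)$ be the number of generators of $E$ occurring in $U_j$. Let $t$ be the number of ends of arcs with labels in $E$ that lie on nodes of $\mathcal W$. Suppose that for $b$ of them the other end of the arc is not on a node of $\mathcal W$. Then
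\[
\sum_{j\ge1}|U_j|=|\mathcal W|,\qquad 2\sum_{j\ge1}e_E(U_j)\le t+b .
\]
\end{lemma}

\begin{proof}
The first statement is clear. For $a\in E$, let $t(a)$ and $b(a)$ be the contributions of the label $a$ to $t$ and $b$. Let $m(a)$ be the largest $j$ such that $a$ occurs in $U_j$, or $0$ if there is none. Then $\sum_j e_E(U_j)=\sum_{a\in E}m(a)$. The nodes of $\mathcal W$ have $m(a)$ ends of a single type with label $a$. Since the picture is reduced, each of these is either counted by $b(a)$ or joined to one of the remaining $t(a)-m(a)$ ends. Hence $2m(a)\le t(a)+b(a)$. Now sum over $a$.
\end{proof}

\section{Random surfaces of bounded degree}\label{surfaces}

Fix a number $\beta$ and an even integer $\gamma\ge8$ such that
\begin{equation}\label{parameters}
\beta_*<\beta<\frac{1+\beta_*}2,\qquad \gamma(kd-1)\ge3,\qquad \Big(\frac k2-1\Big)(\beta-\beta_*)>\frac2\gamma .
\end{equation}
Note that $\beta<1$, and put $N=\lceil n^\beta\rceil$.

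Gluing the sides of finitely many $k$-gons in pairs always produces a closed surface, possibly disconnected or non-orientable. Its {\it dual graph} has a vertex for each face and an edge for each glued pair of sides. A uniformly random gluing has vertices of very large degree. The construction below keeps the degrees bounded, at the price of making a sparse set of gluings non-random.

\begin{lemma}\label{base}
There is a compact connected surface $P$, glued from $k$-gons, with the following properties. All its vertices lie on $\partial P$, and $\partial P$ is a single circle with two edges. Its dual graph is obtained by deleting one edge from a $k$-regular graph $\Gamma_0$ of girth greater than $\gamma$.
\end{lemma}

\begin{proof}
Since free groups are residually finite, the complete graph $K_{k+1}$ has a finite connected cover of girth greater than $\gamma$. Let $\Gamma_0$ be a connected four-fold cover of that graph. Its number of vertices $F_0$ is divisible by $4$.

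Glue $F_0$ polygons in any way with dual graph $\Gamma_0$. If the resulting surface has more than one vertex, some edge joins two distinct vertices. Regluing this edge in the opposite direction splices their two links into one circle, and does not change the dual graph. (This is the classical way to get a one-face embedding of a graph.) So we may assume that there is just one vertex.

The Euler characteristic $1-kF_0/2+F_0$ is then odd, so the surface is non-orientable. Its edges are loops generating the fundamental group, so one of them is one-sided. Cutting along this edge gives $P$.
\end{proof}

Take $N$ numbered copies of each polygon of $P$. For each interior edge of $P$, glue the copies of the two adjacent polygons according to an independent uniformly random permutation. As $P$ has no interior vertices, the result is an unbranched $N$-fold cover of $P$. Each of its boundary circles has even length. Glue every such circle to itself by the half-turn, and call the edges so formed {\it seams}.

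We obtain a random closed surface $\Sigma$ with $F_0N$ faces. Each of its vertices comes from two vertices of the cover, and so has at most $2kF_0$ corners. Let $\Gamma$ be the dual graph of $\Sigma$. Edges of $\Gamma$ dual to seams will also be called seams.

\begin{lemma}\label{seams}
The graph $\Gamma$ has girth greater than $\gamma$. A subgraph of $\Gamma$ with $s$ vertices and minimum degree at least two contains at most $2s/\gamma$ seams.
\end{lemma}

\begin{proof}
Call a face {\it marked} if one of its sides is a seam. Marked faces lie over the two distinct ends of the deleted edge of $\Gamma_0$, and each has exactly one such side. A nontrivial non-backtracking path in $\Gamma$ which avoids seams projects to a non-backtracking path in $\Gamma_0$ avoiding the deleted edge. Hence it has length greater than $\gamma$ if it is closed, and at least $\gamma$ if both its ends are marked. The girth bound follows.

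For each seam of the given subgraph, choose one of its endpoints. From there, follow a non-backtracking path with $\gamma/2$ vertices in the subgraph, starting along an edge which is not a seam. By the first paragraph these paths avoid seams, are simple, and are pairwise disjoint.
\end{proof}

A {\it pattern} is a finite set of $k$-gons with some disjoint pairs of sides glued. An {\it embedding} of a pattern identifies its polygons with distinct faces of $\Sigma$, so that glued sides remain glued in the same way.

\begin{lemma}\label{count}
There is $C=C(k,\gamma)$ such that, for every pattern with $s$ polygons and $i$ glued pairs, the expected number of embeddings is at most
\[
C^sN^{\,s-i+2s/\gamma}.
\]
\end{lemma}

\begin{proof}
If a polygon has exactly one glued side, its position is determined by that of its neighbour, and deleting it preserves $s-i$. A polygon with no glued side has at most $2kF_0N$ positions, and deleting it lowers $s-i$ by one. We may therefore assume that every polygon has at least two glued sides.

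An embedding is specified by the projection of each polygon to $P$, with at most $(2kF_0)^s$ choices in all, and by the numbers of the copies, with at most $N^s$ choices. The projection determines the number $u$ of glued pairs that go to seams. By Lemma \ref{seams}, only projections with $u\le2s/\gamma$ can contribute. The other $i-u$ pairs prescribe $i-u$ values of the random permutations. Since $N!/(N-j)!\ge(N/3)^j$ for $j\le N$, these values are all taken with probability at most $(3/N)^{i-u}$. As $i\le ks/2$, the lemma follows.
\end{proof}

\begin{corollary}\label{small}
For fixed $M$, a.a.s.\ every connected subgraph of $\Gamma$ with $s\le M$ vertices has at most $kds-1$ edges.
\end{corollary}

\begin{proof}
If $s\le\gamma$, the subgraph is a tree and has $s-1\le kds-1$ edges. In general there are boundedly many patterns with at most $M$ polygons. By Lemma \ref{count}, a.a.s.\ none with $i>s+2s/\gamma$ embeds. For $s>\gamma$ we have $s+2s/\gamma\le kds-1$ by (\ref{parameters}).
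\end{proof}

Next we label $\Sigma$. Orient its edges and choose a starting corner and a direction on each face, by any fixed rule. Label the edges by distinct generators, uniformly at random; this is possible because $N=o(n)$. By the girth bound, each face has $k$ distinct edges and two faces share at most one edge. So the faces spell distinct words of $\Omega$. Let $A$ be the set of these words.

\begin{lemma}\label{spread}
There is $\theta>0$ such that $A$ is $pn^{-\theta}$-spread for all large $n$.
\end{lemma}

\begin{proof}
Let $S\subset\Omega$ have $s$ elements, with $\PP(S\subset A)>0$. Each generator appears at most twice in $S$. Take one labelled polygon for each word of $S$, and glue the sides which have the same generator. This gives a pattern with $i\le ks/2$ glued pairs and $ks-i$ distinct labels.

If $S\subset A$, this pattern has an embedding which respects the labels. Given $\Sigma$ and an embedding, the random labels agree with those of the pattern with probability at most $(3/n)^{ks-i}$. By Lemma \ref{count}, with a constant $C'$,
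\[
\PP(S\subset A)\le C'^{\,s}N^{\,s-i+2s/\gamma}\,n^{\,i-ks}\le\big(C'N^{1-k/2+2/\gamma}\,n^{-k/2}\big)^s .
\]
The second inequality uses $N\le n$ and $i\le ks/2$. By (\ref{exponent}), the quantity in brackets is at most
\[
p\cdot n^{-(k/2-1)(\beta-\beta_*)+2/\gamma+o(1)},
\]
and the last condition in (\ref{parameters}) completes the proof.
\end{proof}

\section{Essential surfaces in random presentation complexes}

We now prove Theorem A.

\begin{theorem}\label{exists}
For every $\epsilon>0$, a.a.s.\ $G$ contains a quasiconvex subgroup isomorphic to the fundamental group of a closed orientable surface of genus $g$, where $2\le g\le n^{\beta_*+\epsilon}$.
\end{theorem}

Choose $\beta<\beta_*+\epsilon$ and $\gamma$ satisfying (\ref{parameters}), and let $Z$ be the labelled surface of \S\ref{surfaces}. By Lemma \ref{spread} and Theorem \ref{coupling}, we may define $Z$ and $R$ on one probability space so that $A\subset R$ a.a.s., and
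\begin{equation}\label{dominate}
\PP(U\subset R\mid Z)\le(2p)^{|U|}\qquad\mbox{for all }U\subset\Omega\setminus A .
\end{equation}
We work on this space for the rest of the section, and identify a face of $\Sigma$ with its word. When $A\subset R$, the labels define a map $\phi:\Sigma\to X$ which is injective away from the vertices.

\subsection{The number of extensions}

\begin{lemma}\label{extension}
For fixed $M$, the following holds a.a.s. Let $B\subset\Sigma$ be a connected subcomplex with at most $M$ edges. Let $U\subset R$ have at most $M$ elements, and suppose that no face in $U\cap A$ has an edge in $B$. Then at least $k|U|/2$ of the generators occurring in $U$ do not label edges of $B$.
\end{lemma}

\begin{proof}
Split $U\cap A$ into the components $W_1,\dots,W_j$ of the subgraph it induces in $\Gamma$. Put $t=|U\setminus A|$. Let $e'$ be the number of generators occurring in $U\setminus A$ which label no edge of $B,W_1,\dots,W_j$.

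Condition on $Z$, and fix the bounded integers $j,t,e'$. Since the vertex degrees of $\Sigma$ are bounded, there are $O(N^{j+1})$ choices for $B,W_1,\dots,W_j$. After that there are $O(n^{e'})$ choices for $U\setminus A$. By (\ref{dominate}), the expected number of such configurations with $U\setminus A\subset R$ is $O(N^{j+1}n^{e'}p^t)$. Hence a.a.s.\ every configuration that is present satisfies
\[
e'\ge k(1-d)t-(j+1)\beta .
\]

By Corollary \ref{small}, a.a.s.\ the faces of each $W_l$ together have at least $k(1-d)|W_l|+1$ distinct edges. These sets of edges are disjoint from one another and from $B$. Let $e$ be the number of generators counted in the statement. As $\beta<1$, we get
\[
e\ge e'+\sum_{l=1}^j\big(k(1-d)|W_l|+1\big)\ge k(1-d)|U|-\beta .
\]
For nonempty $U$ it follows that
\[
2e-k|U|\ge k(1-2d)-2\beta\ge\beta_*-2\beta>-1,
\]
by (\ref{parameters}). The left-hand side is an integer, so it is nonnegative.
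\end{proof}

\subsection{Short paths on the surface}

\begin{lemma}\label{paths}
For fixed $T$, the following statements hold a.a.s.
\begin{enumerate}
\item[{\rm(i)}] A closed edge path in $\Sigma$ of length at most $2T$ whose label is trivial in $G$ is null-homotopic in $\Sigma$.
\item[{\rm(ii)}] Let $\alpha$ be an edge path in $\Sigma$ whose label equals a word $w$ in $G$, and let $|\alpha|,|w|\le T$. Then $\alpha$ is homotopic in $\Sigma$, relative to its endpoints, to an edge path of length at most $|w|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $A\subset R$, that Corollary \ref{hyp} holds, and that Lemma \ref{extension} holds with $M=\lceil 2T+2kT/c\rceil$. We begin by treating both statements together. In (i), let $\alpha$ be the closed path and $w$ the empty word.

Take a reduced picture on a disc with boundary word $\alpha w^{-1}$ and at most $2T/c$ nodes. Form the union of $\alpha$ with all closed faces of $\Sigma$ that are carried by nodes, and let $B$ be its component containing $\alpha$. Then $B$ has at most $M$ edges. Call a node {\it old} if it carries a face of $B$, and {\it new} otherwise. A face of $\Sigma$ carried by a new node is disjoint from $B$.

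Let $E$ be the set of generators which do not label edges of $B$, and let $|w|_E$ be the number of letters of $w$ from $E^{\pm1}$. Let $h$ be the number of ends of arcs on new nodes whose labels are not in $E$. We apply Lemma \ref{levels} to the set $\mathcal W$ of new nodes. Here $t=k|\mathcal W|-h$. An arc with label in $E$ cannot end on an old node or on $\alpha$, so $b\le|w|_E$. Lemma \ref{extension} applies to each set $U_j$, and we obtain
\[
k|\mathcal W|=\sum_jk|U_j|\le2\sum_je_E(U_j)\le k|\mathcal W|-h+|w|_E .
\]
Thus
\begin{equation}\label{contacts}
h\le|w|_E .
\end{equation}

In case (i) this says that all arcs meeting new nodes have labels in $E$. Erase the new nodes, and all arcs and circles with labels in $E$. What remains is a picture with boundary word $\alpha$ which uses only edges and faces of $B$. So $\alpha$ is null-homotopic in the complex obtained from $B$ by identifying all its vertices. That complex is homotopy equivalent to a wedge of $B$ with circles, and hence $\alpha$ is null-homotopic in $B$. This proves (i).

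For (ii), let $\Sigma_1$ be the component of $\Sigma$ containing $\alpha$. Let $\hat\Sigma$ be its cover corresponding to the kernel of $\phi_*:\pi_1(\Sigma_1)\to G$. The lift $\hat\Sigma\to\tilde X$ is injective on open edges and faces. Indeed, two such cells with the same image lie over the same cell of $\Sigma_1$, so they differ by a deck transformation, and the deck group is a subgroup of $G$ acting freely on $\tilde X$. We identify these cells with their images.

Lift $\alpha$ to a path $\hat\alpha$ in $\hat\Sigma$, and lift the picture to $\tilde X$ compatibly. Each node now determines a 2-cell of $\tilde X$, and each arc determines an edge. Call an arc {\it active} if its label is not in $E$ and its edge lies in $\hat\Sigma$. Every arc ending on $\alpha$ is active.

A lift of a face of $\Sigma$ to $\tilde X$ is determined by any one of its edges. So if an old node meets an active arc, its 2-cell lies in $\hat\Sigma$ and all its arcs are active. Let $z$ be the sum of the 2-cells of these old nodes, taken modulo 2.

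Add up the edges of the active arcs modulo 2, once for each end. The result is zero. Therefore $\hat\alpha+\partial z$ equals the contribution of those ends of active arcs which lie on new nodes or on $w$. By (\ref{contacts}), the number of such ends is at most
\[
h+|w|-|w|_E\le|w| .
\]
As a 1-chain in $\hat\Sigma$, the sum $\hat\alpha+\partial z$ has the same boundary as $\hat\alpha$. Its support therefore contains a path of length at most $|w|$ joining the endpoints of $\hat\alpha$; if they coincide, take the constant path. Let $\alpha'$ be its projection to $\Sigma_1$. The loop $\alpha'\alpha^{-1}$ has length at most $2T$ and lies in the kernel of $\phi_*$. By (i) it is null-homotopic in $\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{exists}}

Let $\delta$ be the constant of Corollary \ref{hyp}, and fix an integer $T>8\delta+3$. Note that $T$ does not depend on $n$. Assume that Corollary \ref{hyp} and Lemma \ref{paths} hold.

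Let $\Sigma_1$ be a component of $\Sigma$, with $F_1\le F_0N$ faces. The corners at a vertex form a closed non-backtracking walk in $\Gamma$, so there are more than $\gamma\ge8$ of them. Hence
\[
-\frac{kF_1}2\le\chi(\Sigma_1)\le F_1\Big(\frac k8-\frac k2+1\Big)<0 .
\]

Consider the lift $\tilde\phi:\tilde\Sigma_1\to\tilde X$ to universal covers, with the path metrics on their 1-skeleta. By Lemma \ref{paths}(ii), $\tilde\phi$ takes geodesic edge paths of length at most $T$ to geodesics. So it takes every geodesic to a $(T-2)$-local geodesic. In a $\delta$-hyperbolic geodesic space, an $L$-local geodesic with $L>8\delta$ is a quasigeodesic with constants depending only on $L$ and $\delta$, see \cite[III.H.1.13]{BH}. Thus $\tilde\phi$ is a quasi-isometric embedding.

It follows that the kernel of $\phi_*$ is finite. Since $\pi_1(\Sigma_1)$ is torsion free, $\phi_*$ is injective. Its image is undistorted in the hyperbolic group $G$, and hence quasiconvex. Passing to the orientation cover if necessary, we get a quasiconvex surface subgroup of genus
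\[
2\le g\le1+kF_0N/2\le n^{\beta_*+\epsilon}.
\]
The existence of such a subgroup is a property of $R$ alone, so the theorem follows. \qed

\section{Absence of surface subgroups of small genus}

\begin{theorem}\label{absent}
For every $\epsilon>0$, the following holds a.a.s. If $\Theta$ is a closed orientable surface of genus at most $n^{\beta_*-\epsilon}$, then every homomorphism $\pi_1(\Theta)\to G$ lifts to the free group on $a_1,\dots,a_n$.
\end{theorem}

\begin{proof}
We may assume that $\epsilon\le\beta_*$. Realize the homomorphism by a map $\Theta\to X$, and represent this map by a reduced picture. Since $\partial\Theta$ is empty, Theorem \ref{iso} shows that the picture has no nodes. Thus the map is homotopic into the 1-skeleton of $X$.
\end{proof}

A surface group does not embed in a free group. Theorems \ref{exists} and \ref{absent} therefore give:

\begin{corollary}\label{genus}
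For every $\epsilon>0$, a.a.s.\ the least genus of a surface subgroup of $G$ lies between $n^{\beta_*-\epsilon}$ and $n^{\beta_*+\epsilon}$.
\end{corollary}

\begin{remark}\label{uniform}{\rm
Suppose instead that $R$ is a uniformly random subset of $\Omega$ of a prescribed size $n^{kd+o(1)}$, and put $p=|R|/|\Omega|$. There are a $(p/2)$-random set $V$ and an independent $2p$-random set $V'$ such that $V\subset R\subset V\cup V'$, a.a.s. Apply Theorem \ref{coupling} to $V$, keeping $V'$ independent of $(Z,V)$. Then $A\subset R$ a.a.s., and (\ref{dominate}) holds for $V\cup V'$ with $3p$ in place of $2p$. The conclusions of Lemma \ref{extension} and of Lemma \ref{sparse} below pass from $V\cup V'$ to its subset $R$. Everything else is deduced from these deterministically, so Theorems A, B and C hold in this model too.}
\end{remark}

\appendix
\section{Appendix: Proof of Theorem \ref{iso}}

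The proof has a local part, saying that small sets of relators are sparse, and a global part. For the latter we use a separator theorem in place of Gromov's local-to-global principle, since our surfaces have large genus.

\begin{lemma}\label{sparse}
For $0<\beta''<\beta_*$ there is $c>0$ such that a.a.s., for all $1\le t\le n^{\beta''}$, at least $(k/2+c)t$ generators occur in every set of $t$ relators.
\end{lemma}

\begin{proof}
Put $c=\frac12(k/2-1)(\beta_*-\beta'')$ and $e=\lfloor(k/2+c)t\rfloor$, so that $t\le e\le n$. A set violating the statement consists of words in some $e$ generators. With a constant $C$, the expected number of such sets of size $t$ is at most
\[
\binom ne\binom{(2e)^k}{t}p^t\le\Big(C\Big(\frac nt\Big)^{k/2+c}t^{k-1}p\Big)^t\le\big(Cn^{k/2+c}\,n^{\beta''(k/2-1)}p\big)^t .
\]
By (\ref{exponent}), the last bracket is $n^{-c+o(1)}$. Now sum over $t\ge1$.
\end{proof}

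\begin{theorem}[Gilbert, Hutchinson and Tarjan \cite{GHT}]\label{separator}
A graph with $x$ vertices which embeds in the orientable surface of genus $g$ has a set of $O(\sqrt{(g+1)x})$ vertices whose removal leaves no component with more than $2x/3$ vertices. The implied constant is absolute.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{iso}]
Choose $\beta'<\beta''<\beta_*$, put $M=n^{\beta''}$, and assume the conclusion of Lemma \ref{sparse}. Consider a reduced picture with $F$ nodes on a surface of genus $g\le n^{\beta'}$, with $L$ ends of arcs on the boundary.

Let $\mathcal W$ be a set of at most $M$ nodes, and let $b(\mathcal W)$ be the number of arcs with exactly one end on $\mathcal W$. Apply Lemma \ref{levels} with $E$ the set of all generators, and apply Lemma \ref{sparse} to each nonempty $U_j$. This gives $(k+2c)|\mathcal W|\le k|\mathcal W|+b(\mathcal W)$, that is,
\begin{equation}\label{local}
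b(\mathcal W)\ge2c|\mathcal W| .
\end{equation}

The nodes and the arcs between them form a graph of genus at most $g$. As long as this graph has a component with $x>M$ nodes, delete from that component the set given by Theorem \ref{separator}. Charge the deletion equally to the $x$ nodes, so that each pays $O(\sqrt{(g+1)/x})$. The successive values of $x$ for which a given node pays all exceed $M$, and decrease by a factor of at least $3/2$ each time. Hence the total number of deleted nodes is
\[
D=O\big(F\sqrt{(g+1)/M}\big)=o(F),
\]
uniformly over all pictures.

Every remaining component satisfies (\ref{local}). An arc leaving such a component ends on a deleted node or on the boundary. Summing over the components, we get
\[
2c(F-D)\le L+kD .
\]
Therefore $L\ge cF$ for all large $n$.
\end{proof}

\end{document}
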